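\documentclass[10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{example}[thm]{Example}

\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\N}{\mathbf{N}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\Aut}{Aut}

\title{The algebra of BPS states of a link}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
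\maketitle

\begin{abstract}
We prove that the HOMFLY-PT homology groups of any link, summed over all colorings by exterior powers, form a free supercommutative algebra when the framing is sufficiently large. The generators in each color are a finite-dimensional triply graded vector space tensored with a polynomial ring in one variable. This lifts the Ooguri--Vafa product formula from polynomials to homology. In particular, the refined BPS invariants of every link are Laurent polynomials in every framing, and in large framing their coefficients are, up to prescribed signs, dimensions of vector spaces. The product is obtained by inverting an explicit comultiplication on Rickard complexes.
\end{abstract}

\section{Introduction}\label{sec:intro}

The model for this paper is the unknot. Its HOMFLY-PT homology $H_n$ with color $\bigwedge^n$ is the space of polynomial differential forms on the $n$th symmetric power of the line. These are the $\mathfrak S_n$-invariant forms on affine $n$-space, so
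\begin{equation}\label{eq:unknot}
\bigoplus_{n\ge0}H_n\;\cong\;\Sym\big(\cB\otimes\Q[u]\big),\qquad \cB=\Q\langle 1,du\rangle,
\end{equation}
where $\Sym$ denotes the free supercommutative algebra. All colors are freely generated by two states and the variable $u$.

Ooguri and Vafa \cite{OV} predicted that the colored HOMFLY-PT polynomials of every knot behave as if there were such an isomorphism. Their generating series should be an infinite product whose exponents count BPS states, finitely many in each color. The prediction was sharpened by Labastida--Mari\~no--Vafa \cite{LMV} and proved by Liu--Peng \cite{LP}. Gukov--Schwarz--Vafa \cite{GSV} then proposed that link homology is itself a space of BPS states. Together, these ideas ask for a version of \eqref{eq:unknot} for the homology groups of an arbitrary link.

Direct computation is not a practical route to this. Already for $k$ crossings on two strands colored by $b$, Wang's minimal complex \cite{Wang} has $1+k+\cdots+k^b$ indecomposable summands and an intricate differential; see \cite{WangLoop,Xu} for the resulting homology of two-strand torus knots. For general knots, Wedrich's spectral sequences \cite{Wed} bound the homology in color $n$ from below by $n$ copies of the uncolored homology. We show that \eqref{eq:unknot} generalizes to all links, and we do so without simplifying any complex.

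Let $L$ be the closure of a braid with $m$ strands and $\ell$ crossings, and let $I$ be its set of components. For $n\in\N^I$, let $H_n$ be the unreduced HOMFLY-PT homology of $L$ over $\Q$ with component $i$ colored by $\bigwedge^{n_i}$ \cite{MSV,WW}, normalized as in section~\ref{subsec:homology}. It has Hochschild, quantum and homological gradings, which we record by variables $\alpha,q,t$. The \emph{parity} of a class is the sum of its Hochschild and homological degrees. Put $|n|=\sum_i n_i$. For $f\in\Z$, define
\[
\cH_f=\bigoplus_{n\in\N^I}q^{-f|n|^2}H_n,
\]
with the parity of the $n$th summand shifted by $f|n|$. For a knot, changing $f$ by one is the usual change of framing, up to a regrading that is linear in $n$. For a link, $f$ acts on the normalization as though it were added to every entry of the linking matrix.

\begin{thm}\label{thm:main}
If $f\ge 2m^2(2m+3\ell)$, then $\cH_f$ has the following structure.
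\begin{enumerate}
\item $\cH_f$ is an associative, unital, supercommutative algebra, graded by the color $n$ and by the three gradings.
\item There are triply graded vector spaces $\cB_n$ for $n\neq0$ and an isomorphism of graded algebras
\[
\cH_f\;\cong\;\Sym\Big(\bigoplus_{n\ne0}\cB_n\otimes\Q[u]\Big),
\]
where $u$ is even and has degree $q^2$.
\item Each $\cB_n$ is finite-dimensional.
\end{enumerate}
\end{thm}

We call $\cB_n$ the \emph{space of BPS states} in color $n$. To state the numerical consequence, let
\[
P_n=\sum_{i,j,k}(-\alpha)^iq^j(-t)^k\dim H_n^{i,j,k}
\]
be the Poincar\'e series of $H_n$. The signs cause no cancellation, and setting $t=1$ gives the colored HOMFLY-PT polynomial in our normalization. For a sum of monomials $M$ with integer coefficients, write $\Exp(\sum c_MM)=\prod(1-M)^{-c_M}$.

\begin{cor}\label{cor:integrality}
For every link $L$ and every symmetric integer matrix $(\omega_{ij})_{i,j\in I}$, there are $\Omega_n\in\Z[\alpha,q^{\pm1},t]$ with
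\[
\sum_{n\in\N^I}(-q)^{\sum\omega_{ij}n_in_j}\,P_n\,z^n=\Exp\Big(\sum_{n\neq0}\frac{\Omega_n\,z^n}{1-q^2}\Big).
\]
If every $\omega_{ij}$ equals $-f$, with $f$ as in Theorem~\ref{thm:main}, then the coefficient of $\alpha^iq^jt^k$ in $\Omega_n$ is $(-1)^{i+k+f|n|}\dim\cB_n^{i,j,k}$.
\end{cor}

At $t=1$ this is Ooguri--Vafa integrality for exterior powers. The new content is that the formula holds before taking Euler characteristics, and that its exponents are dimensions.

\begin{example}
For the unknot, $P_n=\prod_{i=1}^n(1-\alpha q^{2i})/(1-q^{2i})$. If $f$ is even, then
\[
\Omega_1=q^{-f}(1-\alpha q^2),\qquad \Omega_2=q^{-4f}(1-\alpha q^2)(1-\alpha q^4)\,\frac{1-q^{2f}}{1-q^4}.
\]
So $\dim\cB_2=2f$ for large even $f$. For negative even $f$, the coefficients of $\Omega_2$ have the wrong signs. Some lower bound on $f$ is therefore necessary in Theorem~\ref{thm:main}, although ours is far from optimal.
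\end{example}

\begin{rem}
Refined BPS invariants were studied in examples by Garoufalidis--Kucharski--Su\l kowski \cite{GKS}, and for torus knots by Kameyama--Nawata \cite{KN}. The knots--quivers correspondence \cite{KRSS,SW} explains the product formula for polynomials by identifying their generating series with that of a symmetric quiver. Its homological version is conjectured for links with the exponential growth property; see \cite[Conjecture 2]{Hig}. The cohomological Hall algebra of a symmetric quiver is free, as conjectured by Kontsevich--Soibelman \cite{KS} and proved by Efimov \cite{Efi}. Theorem~\ref{thm:main} is the analogue of Efimov's theorem for link homology itself. It makes no growth assumption and does not produce a quiver. We do not treat reduced homology, or the finer genus expansion of \cite{LMV}.
\end{rem}

The construction starts from a comultiplication $\Delta\colon H_{n'+n''}\to H_{n'}\otimes H_{n''}$, defined crossing by crossing.

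\begin{example}
The Rickard complex of a positive crossing colored by $2$ has three terms $T_0\to T_1\to T_2$, each of which is a ring. Writing every alphabet as a union of two halves gives ring maps from these terms to the terms of the square $(T_0\to T_1)\otimes(T_0\to T_1)$ formed from two uncolored crossings. They become a chain map once the last is multiplied by $x'-x''$, where $x',x''$ are the variables on the top edge of the web $T_2$.
\end{example}

After extension of scalars, $\Delta$ is invertible up to a power of a resultant. The main technical point is that this power is bounded independently of the colors. A single change of framing then absorbs it in all colors at once, and the inverse of $\Delta$ becomes the product.

\begin{rem}
The decomposition of a colored crossing into crossings of smaller colors, after separating the variables, goes back to Rose--Wedrich \cite{RW} and underlies \cite{Wed}. What we add is a coassociative map that is defined before any localization, together with the uniform bound. Deducing freeness from a compatible coproduct is an idea from Donaldson--Thomas theory \cite{DM,DMo}. The use of factorization to confine generators to the small diagonal is modeled on \cite{Efi} and \cite[section 5.3]{Oko}.
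\end{rem}

Section~\ref{sec:prelim} gives a model of Rickard complexes by explicit formulas. We construct the comultiplication in section~\ref{sec:coproduct} and the product in section~\ref{sec:product}. Theorem~\ref{thm:main} and Corollary~\ref{cor:integrality} are proved in section~\ref{sec:main}.

\section{Preliminaries}\label{sec:prelim}

In section~\ref{subsec:webs}, we describe the ring of a web and estimate how far it is from splitting as a product. In sections~\ref{subsec:rickard} and \ref{subsec:homology}, we define Rickard complexes and colored homology. We work over $\Q$ throughout.

\subsection{Alphabets and webs}\label{subsec:webs}

An \emph{alphabet} is a finite set of variables of $q$-degree $2$. Write $\Lambda(X)$ for the ring of symmetric polynomials in $X$, and $\Lambda(X|Y)=\Lambda(X)\otimes\Lambda(Y)$. Set
\[
\Res(X,Y)=\prod_{x\in X,\,y\in Y}(x-y),\qquad p_X(w)=\prod_{x\in X}(w-x).
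\]
The polynomials $h_i(X-Y)$ are defined by the expansion $p_Y/p_X=w^{|Y|-|X|}\sum_{i\ge0}h_i(X-Y)w^{-i}$ at infinity.

Let $\Gamma$ be a braid-like web in the sense of \cite[section 2.3]{Wang}, where we allow edges colored by $0$. Each edge carries an alphabet whose size is its color. The ring $T_\Gamma$ is generated by the symmetric polynomials in these alphabets, subject to the relation $p_Xp_Y=p_U$ whenever edges $X$ and $Y$ join to form $U$. It is the singular Bott--Samelson bimodule of $\Gamma$ without its grading shift. The symmetric polynomials in the union $S$ of the alphabets along a vertical line do not depend on the line, so $T_\Gamma$ is a $\Lambda(S)$-algebra.

Reading $\Gamma$ from left to right, we build $T_\Gamma$ from $\Lambda(S)$ by successive free extensions of the form
\begin{equation}\label{eq:step}
T\;\subset\; T\otimes_{\Lambda(U)}\Lambda(Y|U-Y).
\end{equation}
It takes $m-1$ steps to create $m$ left boundary edges, and one more step for each vertex at which an edge divides. Let $e(\Gamma)$ be the total number of steps.

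A \emph{state} of $\Gamma$ assigns to each edge a subset of $S$ whose size is the color, so that the subsets partition $S$ along every vertical line and are compatible at vertices. The ring $T_\Gamma\otimes_{\Lambda(S)}\Q(S)$ is the ring of $\Q(S)$-valued functions on states. Since $T_\Gamma$ is free over $\Lambda(S)$, it embeds in this ring, and identities may be checked on states.

\begin{df}
A map $g$ of modules over a commutative ring is \emph{invertible up to} an element $\theta$ if there is a module map $g'$ with $gg'=\theta$ and $g'g=\theta$.
\end{df}

This property is preserved by base change, and the elements $\theta$ multiply under composition. It holds if $g$ is injective and $\theta$ kills its cokernel. It implies that $\theta$ kills both the kernel and the cokernel of $g$.

Now fix a decomposition $S=S'\sqcup S''$ and put
\[
Z=\Lambda(S'|S''),\qquad \rho=\Res(S',S'').
\]
A \emph{splitting} of $\Gamma$ is a pair of webs $\Gamma',\Gamma''$ on the same graph, of widths $|S'|$ and $|S''|$, whose colors add up to those of $\Gamma$. Substituting $U'\sqcup U''$ for the alphabet $U$ of each edge defines a ring map $T_\Gamma\to T_{\Gamma'}\otimes T_{\Gamma''}$, which we call \emph{restriction}.

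\begin{lem}\label{lem:restriction}
The map $Z\otimes_{\Lambda(S)}T_\Gamma\to\prod T_{\Gamma'}\otimes T_{\Gamma''}$, where the product is over all splittings, is invertible up to $\rho^{e(\Gamma)}$.
\end{lem}
\begin{proof}
First consider a single step. For $U=U'\sqcup U''$, we claim that
\begin{equation}\label{eq:grass}
\Lambda(U'|U'')\otimes_{\Lambda(U)}\Lambda(Y|U-Y)\longrightarrow\prod_{|Y'|+|Y''|=|Y|}\Lambda(Y'|U'-Y')\otimes\Lambda(Y''|U''-Y'')
\end{equation}
is injective with cokernel killed by $\Res(U',U'')$. We may check this after the faithfully flat extension from $\Lambda(U'|U'')$ to $\Q[U]$. The source becomes the torus-equivariant cohomology of a Grassmannian. By \cite{GKM}, it consists of the tuples of polynomials $(g_Y)$, indexed by subsets $Y\subseteq U$ of the given size, such that $x-y$ divides $g_Y-g_{Y-x+y}$ whenever $x\in Y$ and $y\notin Y$. The target has the same description, with the condition imposed only when $x$ and $y$ both lie in $U'$ or both lie in $U''$. Multiplying by $\Res(U',U'')$ enforces the remaining conditions, which proves the claim.

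We now induct on $e(\Gamma)$. After a step \eqref{eq:step}, the new map is the base change of the old one, followed on each factor by a base change of \eqref{eq:grass}. In each factor, $\Res(U',U'')$ divides $\rho$, because $U$ is one of the alphabets along a vertical line. So the step costs one power of $\rho$.
\end{proof}

\subsection{Rickard complexes}\label{subsec:rickard}

Let $a+b=c+d$. Take alphabets $A,B$ of sizes $a,b$ at the bottom left and top left, and $D,C$ of sizes $d,c$ at the bottom right and top right. For $0\le j\le\min(b,c)$, let
\[
T_j=\Lambda(X|B-X|A)\otimes_{\Lambda(X|S-X)}\Lambda(X|C-X|D),\qquad |X|=j,
\]
and let $T_j=0$ otherwise. This is the ring of the two-rung ladder whose top middle edge carries $X$. A state consists of two partitions $S=A\sqcup B=C\sqcup D$ and a subset $X$ of $B\cap C$. We write
\[
E=B\cap C,\qquad O=A\cap D,\qquad\text{so that}\qquad p_O/p_E=p_D/p_B=p_A/p_C.
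\]
For $k\ge0$, define operators on functions of states by keeping the partitions fixed and setting
\begin{align*}
(\xi_kg)(X)&=\sum_{x\in X}\frac{x^k}{\Res(x,X-x)}\,g(X-x),\\
(\xi_k^*g)(X)&=\sum_{x\in E-X}\frac{x^k\Res(x,O)}{\Res(x,E-X-x)}\,g(X+x).
\end{align*}

\begin{lem}\label{lem:operators}
These formulas define bimodule maps $\xi_k\colon T_j\to T_{j+1}$ and $\xi^*_k\colon T_{j+1}\to T_j$. They satisfy $\xi_0\xi_0=0$, $\xi_0^*\xi_0^*=0$, and
\[
\xi_k\xi_l^*+\xi_l^*\xi_k=h_{k+l+1+d-b}(B-D).
\]
\end{lem}
\begin{proof}
Each $T_j$ is generated by symmetric polynomials in $X$ and in the boundary alphabets. Hence, for $g$ in one of these rings, $g(X\pm x)$ is a polynomial in $x$ whose coefficients are such symmetric polynomials. By the residue theorem, the two sums
\[
\sum_{x\in X}\frac{x^i}{\Res(x,X-x)}\qquad\text{and}\qquad\sum_{x\in E-X}\frac{x^i\Res(x,O)}{\Res(x,E-X-x)}
\]
are the coefficients of $w^{-1}$ in $w^i/p_X$ and in $w^ip_Dp_X/p_B$. These are again such polynomials, so the operators preserve the rings. They are linear over the boundary alphabets by construction.

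For the relations, fix the two partitions and consider the exterior algebra on symbols $e_x$ for $x\in E$. For $X=\{x_1,\dots,x_j\}$, the element
\[
v_X=\prod_{r<s}(x_r-x_s)\;e_{x_1}\wedge\dots\wedge e_{x_j}
\]
is independent of the ordering, and $v_{X+x}=\Res(x,X)\,e_x\wedge v_X$. Identify $g$ with $\sum_X g(X)v_X$. Then $\xi_k$ is multiplication by $\sum_x x^ke_x$, and $\xi_l^*$ is contraction with the covector $e_x\mapsto x^l\Res(x,O)/\Res(x,E-x)$. Both square to zero. Their anticommutator is the pairing of the vector with the covector. This is the sum of the residues of $w^{k+l}p_O/p_E=w^{k+l}p_D/p_B$, which is the stated polynomial.
\end{proof}

\begin{df}
Define complexes of bimodules
\[
\cC^+=\Big(\bigoplus_jt^{j}q^{j(j-1)}\,T_j,\ \xi_0\Big),\qquad
\cC^-=\Big(\bigoplus_jt^{c-j}q^{j(j+1)+c^2}\,T_j,\ \xi_0^*\Big).
\]
We use the $q$-grading only when $b=d$, in which case both differentials preserve it.
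\end{df}

When $b=d$, these are the Rickard complexes of the positive and negative crossings. Indeed, the usual complexes \cite{HRW,Wang} have the terms $q^{j^2-ab}T_j$, up to shifts $(tq^{-1})^{\pm j}$. The space of degree one bimodule maps between two consecutive terms is one-dimensional in either direction \cite[section 5.1]{Wang}. The maps $\xi_0$ and $\xi_0^*$ have degree one, and they are nonzero by their description in the proof above. So $\cC^+$ and $\cC^-$ are isomorphic to the usual complexes, in the convention that leaves the term $j=0$ unshifted, multiplied by $q^{ab}$ and $t^cq^{ab+c^2}$ respectively.

The next lemma is known \cite{HRW}, and it is immediate in this model.

\begin{lem}\label{lem:contractible}
If $b>d$, then $\cC^\pm$ is contractible. If $b=d$, then the actions of $\Lambda(B)$ and $\Lambda(D)$ on $\cC^\pm$ are homotopic, as are those of $\Lambda(A)$ and $\Lambda(C)$.
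\end{lem}
\begin{proof}
By Lemma~\ref{lem:operators}, $h_i(B-D)$ is null-homotopic on both complexes for all $i\ge1+d-b$. If $b>d$, this includes $h_0=1$. If $b=d$, it says that the coefficients of $p_D/p_B-1=p_A/p_C-1$ are null-homotopic. Multiply by $p_B$ or by $p_C$.
\end{proof}

\subsection{Colored homology}\label{subsec:homology}

Fix the braid from the introduction, and let $m_i$ be the number of its strands that belong to the component $i$. Given $n\in\N^I$, let $R_n$ be the tensor product of the rings of symmetric polynomials of the $m$ colored left endpoints. Tensoring the complexes $\cC^\pm$ of the crossings, extended by the identity on the other strands, gives a complex $F_n$ of $R_n$-bimodules. Apply Hochschild homology to each term and take homology:
\[
H_n=H\big(\HH_*(R_n,F_n)\big).
\]
Up to an overall grading shift, this is an invariant of the colored link \cite{WW}. We apply no further shift. In particular, $H_0=\Q$, and all Hochschild and homological degrees are nonnegative.

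Let $X_i$ be an alphabet of size $n_i$, and put $\Lambda_n=\bigotimes_{i\in I}\Lambda(X_i)$. By Lemma~\ref{lem:contractible}, the action of $R_n$ on $H_n$ factors through the surjection $R_n\to\Lambda_n$ that identifies the alphabets along each component. Every term of $F_n$ is finite over $R_n$, so $H_n$ is a finitely generated $\Lambda_n$-module.

The derivation $\nabla=\sum_x\partial/\partial x$, which translates all variables simultaneously, acts on the ring of every web. It commutes with $\xi_0$ and $\xi_0^*$, whose formulas involve only differences of variables. So it acts on the Hochschild complex of $F_n$ by the Leibniz rule. We obtain an operator $\nabla$ on $H_n$ of degree $q^{-2}$ that satisfies the Leibniz rule over $\Lambda_n$.

\section{Construction of the comultiplication}\label{sec:coproduct}

We define the comultiplication for one crossing in section~\ref{subsec:crossing} and for a link in section~\ref{subsec:link}. The uniform bound is proved in section~\ref{subsec:bound}.

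\subsection{A single crossing}\label{subsec:crossing}

Choose decompositions $a=a'+a''$, \dots, $d=d'+d''$ with $a'+b'=c'+d'$. We do not assume that $b'=d'$. Let $\cC'^{\pm}$ and $\cC''^{\pm}$ be the complexes for the primed and doubly primed colors. Define $\delta\colon\cC^\pm\to\cC'^\pm\otimes\cC''^\pm$ by letting its component $T_{j'+j''}\to T'_{j'}\otimes T''_{j''}$ be restriction followed by multiplication with $\varepsilon^\pm$, where
\[
\varepsilon^+=\Res(X',X''),\qquad
\varepsilon^-=\Res(X',A'')\,\Res(X'',A')\,\Res(C'-X',C''-X'').
\]

\begin{lem}\label{lem:delta}
The map $\delta$ is a chain map that commutes with $\nabla$. These maps are coassociative, and cocommutative with the Koszul sign rule. If $b'=d'$ and $b''=d''$, then $\delta$ preserves the $q$-grading. Both $\varepsilon^+$ and $\varepsilon^-$ divide $\Res(S',S'')$.
\end{lem}
\begin{proof}
We check on states that $\delta$ is a chain map. In the positive case,
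\[
\frac{\varepsilon^+(X)}{\Res(x,X-x)}=\frac{\varepsilon^+(X-x)}{\Res(x,X'-x)}\quad(x\in X'),\qquad
\frac{\varepsilon^+(X)}{\Res(x,X-x)}=\frac{(-1)^{j'}\varepsilon^+(X-x)}{\Res(x,X''-x)}\quad(x\in X'').
\]
Hence $\delta\xi_0=(\xi_0\otimes1+(-1)^{j'}1\otimes\xi_0)\delta$.

In the negative case, let $x\in E'-X'$. The coefficient of $g(X+x)$ in $\xi_0^*g$ is the corresponding coefficient for $\cC'^-$ multiplied by
\[
\frac{\Res(x,O'')}{\Res(x,E''-X'')}=\frac{\Res(x,A'')}{\Res(x,C''-X'')}=\frac{\varepsilon^-(X+x)}{\varepsilon^-(X)}.
\]
For $x\in E''-X''$, the same computation gives $(-1)^{c'-j'}\varepsilon^-(X+x)/\varepsilon^-(X)$. The sign is the Koszul sign, since $T'_{j'}$ lies in homological degree $c'-j'$.

Resultants are translation invariant, so $\delta$ commutes with $\nabla$. They are multiplicative in each argument, so $\delta$ is coassociative. Exchanging the two halves multiplies $\varepsilon^+$ by $(-1)^{j'j''}$ and $\varepsilon^-$ by $(-1)^{(c'-j')(c''-j'')}$, which gives cocommutativity. If $a'=c'$ and $a''=c''$, then $\varepsilon^+$ has degree $2j'j''$ and $\varepsilon^-$ has degree $2j'j''+2c'c''$. These match the shifts in $\cC^\pm$.

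Finally,
\[
\Res(S',S'')=\Res(X',S'')\,\Res(S'-X',X'')\,\Res(S'-X',S''-X'').
\]
The element $\varepsilon^+$ divides the first factor. The three factors of $\varepsilon^-$ divide these three factors in order.
\end{proof}

\subsection{A link}\label{subsec:link}

Cut the braid by $\ell+1$ vertical lines, with one crossing between each consecutive pair. A \emph{splitting} $\nu$ of the colored braid writes the color of each strand at each line as a sum of two nonnegative integers, called primed and doubly primed. We require that consecutive lines have the same primed total, and that they agree on the strands not involved in the crossing between them.

A splitting determines complexes $F'$ and $F''$, the tensor products of the complexes $\cC'^\pm$ and of the complexes $\cC''^\pm$. The tensor product of the maps $\delta$ is a chain map of $R_n$-bimodules
\[
\delta^\nu\colon F_n\to F^\nu=F'\otimes F''.
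\]

Call $\nu$ \emph{closed} if it is constant along every component of $L$. Closed splittings correspond to decompositions $n=n'+n''$, and for them $F^\nu=F_{n'}\otimes F_{n''}$. Then $\delta^\nu$, the inclusion $R_n\subset R_{n'}\otimes R_{n''}$, and the K\"unneth isomorphism induce a map
\[
\Delta\colon H_{n'+n''}\to H_{n'}\otimes H_{n''}.
\]
We take Koszul signs with respect to parity, that is, total degree in the Hochschild double complex. The K\"unneth isomorphism is associative and symmetric. So Lemma~\ref{lem:delta} gives the following.

\begin{prop}\label{prop:coalgebra}
The maps $\Delta$ are coassociative and supercocommutative, and they are the identity when $n'$ or $n''$ is zero. They are $\Lambda_n$-linear, commute with $\nabla$, and preserve all three gradings. \qed
\end{prop}

\subsection{The uniform bound}\label{subsec:bound}

Fix $n=n'+n''$. Let $\sR=\prod_{i,j\in I}\Res(X_i',X_j'')\in\Lambda_{n'}\otimes\Lambda_{n''}$, and set
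\[
\kappa=m^2(2m+3\ell).
\]

\begin{thm}\label{thm:bound}
The kernel and cokernel of the linear extension
\[
\widetilde\Delta\colon(\Lambda_{n'}\otimes\Lambda_{n''})\otimes_{\Lambda_n}H_n\to H_{n'}\otimes H_{n''}
\]
of $\Delta$ are killed by $\sR^\kappa$.
\end{thm}

\begin{proof}
Let $S$ be the total alphabet of the braid. Write $S=S'\sqcup S''$ with $|S'|=\sum_im_in_i'$, and let $Z$ and $\rho$ be as in section~\ref{subsec:webs}. The ring $\Lambda(S)$ acts centrally on $F_n$, and $Z$ is free over it. So $Z\otimes_{\Lambda(S)}-$ commutes with Hochschild homology and with homology. Below, $\nu$ ranges over all splittings with primed total $|S'|$, and we write $R=R_n$.

\smallskip
\underline{Step 1}: \emph{the map $(\delta^\nu)\colon Z\otimes_{\Lambda(S)}F_n\to\bigoplus_\nu F^\nu$ is invertible up to $\rho^{m-1+3\ell}$ as a map of complexes of bimodules.}

Each summand of $F_n$ is the ring of a web $\Gamma$ made of $\ell$ ladders, so $e(\Gamma)=m-1+2\ell$. A splitting of $\Gamma$ is a splitting $\nu$ of the braid together with a decomposition $j=j'+j''$ at each crossing. On this summand, our map is therefore the map of Lemma~\ref{lem:restriction}, followed on each factor by multiplication with $\ell$ divisors of $\rho$. So it is invertible up to $\rho^{m-1+3\ell}$ term by term. The source is free over $Z$, so the map is injective. It follows that the termwise inverses commute with the differentials.

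\smallskip
\underline{Step 2}: \emph{the natural map}
\[
\bigoplus_\nu H\big(\HH_*(R,F^\nu)\big)\to\bigoplus_{\nu\text{ closed}}H_{n'(\nu)}\otimes H_{n''(\nu)},
\]
\emph{which is zero on the other summands, is invertible up to $\rho$.}

If $b'\neq d'$ at some crossing, then $b'>d'$ or $b''>d''$ there. In that case $F^\nu$ is contractible by Lemma~\ref{lem:contractible}. So assume that $\nu$ is constant along each strand of the braid.

Let $R_{\mathrm L}$ and $R_{\mathrm R}$ be the left and right boundary rings of $F^\nu$. They are free over $R$, so for each term $M$ of $F^\nu$ we have
\[
\HH_*(R,M)=\Tor_*^{R_{\mathrm L}\otimes R_{\mathrm R}}(R_{\mathrm L}\otimes_RR_{\mathrm R},\,M).
\]
Consider $\theta=\Res(S'_{\mathrm L},S''_{\mathrm R})\in R_{\mathrm L}\otimes R_{\mathrm R}$, formed from the primed alphabets on the left and the doubly primed alphabets on the right. It acts on $M$ as $\rho$. The ring $R_{\mathrm L}\otimes_RR_{\mathrm R}$ is the ring of a web with $m$ digons. On a state of this web, $S'_{\mathrm L}$ and $S'_{\mathrm R}$ are subsets of $S$ of the same size, and $\theta$ vanishes unless they are equal.

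If $\nu$ is not closed, then it differs at the two ends of the braid, so the two subsets are never equal. Thus $\theta=0$ in $R_{\mathrm L}\otimes_RR_{\mathrm R}$, and $\rho$ kills $\HH_*(R,M)$.

If $\nu$ is closed, then $R_{\mathrm L}=R_{\mathrm R}=R'$, and $\theta$ kills the kernel of the multiplication map $R'\otimes_RR'\to R'$. Multiplication by $\theta$ therefore factors through $R'$, so this surjection is invertible up to $\theta$. Applying $\Tor$ shows that $\HH_*(R,M)\to\HH_*(R',M)$ is invertible up to $\rho$, naturally in $M$. This completes the step.

\smallskip
\underline{Step 3}. By Steps 1 and 2, the composite
\[
Z\otimes_{\Lambda(S)}H_n\xrightarrow{\ \pi\ }\bigoplus_{\nu\text{ closed}}(\Lambda_{n'(\nu)}\otimes\Lambda_{n''(\nu)})\otimes_{\Lambda_n}H_n\xrightarrow{\ \oplus\widetilde\Delta\ }\bigoplus_{\nu\text{ closed}}H_{n'(\nu)}\otimes H_{n''(\nu)}
\]
is invertible up to $\rho^{m+3\ell}$. Here $\pi$ substitutes $m_i$ copies of each $X_i'$ for $S'$, and likewise for $S''$. In particular, $\rho^{m+3\ell}$ kills the cokernel of each $\widetilde\Delta$.

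Next, $\rho^{m-1}$ kills the cokernel of $\pi$. To see this, apply Lemma~\ref{lem:restriction} to the web of $m$ parallel strands, whose ring is $R$, and tensor over $R$ with $H_n$. The resulting target surjects onto the target of $\pi$.

Now let $v$ be in the kernel of one $\widetilde\Delta$, and regard it as an element of the middle sum. Then $\rho^{m-1}v=\pi(w)$ for some $w$, which lies in the kernel of the composite. Hence $\rho^{m+3\ell}w=0$, and so $\rho^{2m+3\ell}v=0$.

Finally, $\rho$ acts on $\Lambda_{n'}\otimes\Lambda_{n''}$ as $\prod_{i,j}\Res(X_i',X_j'')^{m_im_j}$, which divides $\sR^{m^2}$.
\end{proof}

\section{Construction of the product}\label{sec:product}

From now on, we use only the finite generation of $H_n$, the operator $\nabla$, Proposition~\ref{prop:coalgebra}, and Theorem~\ref{thm:bound}. Fix an integer $f\ge2\kappa$.

\subsection{Labeled variables}

Let $J$ be a finite set with a map to $I$, and let $n\in\N^I$ record the sizes of the fibers. Put $\Q[J]=\Q[x_j:j\in J]$ and
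\[
M_J=\Q[J]\otimes_{\Lambda_n}H_n.
\]
This is functorial for bijections over $I$. The space $H_n$ is recovered as the invariants, or equivalently the coinvariants, of the group $\Aut(J)$ of such bijections. The operator $\nabla$ extends to $M_J$ by the Leibniz rule.

For a partition $P=\{J_1,\dots,J_k\}$ of $J$ into nonempty blocks, put $M_P=M_{J_1}\otimes\dots\otimes M_{J_k}$. We order the blocks arbitrarily and use the Koszul rule to change the order. If $P$ refines $P'$, let $\sR_{P/P'}$ be the product of the resultants $\Res(J_r,J_s)$ over the pairs $r<s$ that lie in a common block of $P'$. Its sign depends on the order. Iterating $\Delta$ gives $\Q[J]$-linear maps
\[
\Delta_{P/P'}\colon M_{P'}\to M_P.
\]
They commute with $\nabla$ and compose transitively. Each is a composite of flat base changes of maps $\widetilde\Delta$, so by Theorem~\ref{thm:bound} its kernel and cokernel are killed by $\sR_{P/P'}^\kappa$. We omit $P'$ from the notation when it has one block.

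\begin{lem}\label{lem:translation}
For each block $J_r$ of $P$, let $N_r$ be a graded $\Q[J_r]$-module that is bounded below in $q$-degree, with an operator $\nabla$ of degree $q^{-2}$ satisfying the Leibniz rule. Let $u_r$ be the mean of the variables in $J_r$. Then $N_r=(\ker\nabla)\otimes\Q[u_r]$, and multiplication by $\sR_P$ is injective on $N_1\otimes\dots\otimes N_k$.
\end{lem}
\begin{proof}
The operator $\nabla$ is locally nilpotent and $[\nabla,u_r]=1$, which gives the first claim. For $j\in J_r$, the element $x_j-u_r$ preserves $\ker\nabla$. View $N_1\otimes\dots\otimes N_k$ as a space of polynomials in $u_1,\dots,u_k$. If $j\in J_r$ and $j'\in J_s$ with $r\ne s$, then $x_j-x_{j'}$ acts as $u_r-u_s$ plus an operator that preserves the polynomial degree. Comparing leading terms shows that it is injective.
\end{proof}

\subsection{Inverting the comultiplication}

\begin{prop}\label{prop:mu}
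Let $P$ refine $P'$, and write $\sR=\sR_{P/P'}$. For each $v\in M_P$, there is a unique element $\mu_{P/P'}(v)\in M_{P'}$ such that
\begin{equation}\label{eq:mu}
\mu_{P/P'}(v)\in\sR^\kappa M_{P'}\qquad\text{and}\qquad\Delta_{P/P'}\,\mu_{P/P'}(v)=\sR^fv.
\end{equation}
The map $\mu_{P/P'}$ is $\Q[J]$-linear and commutes with $\nabla$. Up to sign, it is the tensor product of the corresponding maps for the blocks of $P'$.
\end{prop}
\begin{proof}
Choose $w$ with $\Delta_{P/P'}(w)=\sR^\kappa v$. Since $f-\kappa\ge\kappa$, the element $\sR^{f-\kappa}w$ satisfies \eqref{eq:mu}.

For uniqueness, suppose that $\Delta_{P/P'}(\sR^\kappa w)=0$. By Lemma~\ref{lem:translation}, $\sR$ is injective on $M_P$, so $\Delta_{P/P'}(w)=0$. Since $\sR^\kappa$ kills the kernel, $\sR^\kappa w=0$. The remaining claims follow from uniqueness and the identity $\nabla\sR=0$.
\end{proof}

For $J=J'\sqcup J''$, write $\mu\colon M_{J'}\otimes M_{J''}\to M_J$ for the map associated with the ordered partition $(J',J'')$. Let it be the identity if one of the sets is empty. Denote the parity of $v$, before any shift, by $|v|$. Define
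\[
v'*v''=(-1)^{f|J'||v''|}\,\mu(v'\otimes v'').
\]

\begin{prop}\label{prop:algebra}
Shift the $q$-degree of $M_J$ by $-f|J|^2$ and its parity by $f|J|$. Then $*$ is associative, unital and supercommutative, and it preserves the three gradings.
\end{prop}
\begin{proof}
Let $P=(J_1,J_2,J_3)$. We have
\[
\sR_P=\Res(J_1,J_2)\Res(J_1\sqcup J_2,J_3)=\Res(J_2,J_3)\Res(J_1,J_2\sqcup J_3).
\]
By linearity and coassociativity, both $\mu(\mu\otimes1)$ and $\mu(1\otimes\mu)$ satisfy \eqref{eq:mu} for $P$. So both equal $\mu_P$. The exponent of the sign in $*$ is bilinear, so $*$ is associative as well. More generally, the same argument shows that every iterated product is given by the corresponding $\mu_P$.

Cocommutativity of $\Delta$ and uniqueness give
\[
\mu(v'\otimes v'')=(-1)^{|v'||v''|+f|J'||J''|}\,\mu(v''\otimes v').
\]
Hence exchanging $v'$ and $v''$ in $v'*v''$ produces the sign $(-1)^{(|v'|+f|J'|)(|v''|+f|J''|)}$, as required. Lastly, $\mu$ preserves the Hochschild and homological gradings and raises the $q$-degree by $2f|J'||J''|$. The shifts cancel this increase.
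\end{proof}

\section{Main theorem}\label{sec:main}

For nonempty $J$, let $D_J\subseteq M_J$ be the sum of the images of $\mu_P$ over the partitions $P$ with at least two blocks, and set $Q_J=M_J/D_J$. By Proposition~\ref{prop:mu}, $Q_J$ is a finitely generated graded $\Q[J]$-module with actions of $\nabla$ and $\Aut(J)$. We show in section~\ref{subsec:finite} that these modules are small, and in section~\ref{subsec:free} that they generate freely.

\subsection{Finiteness}\label{subsec:finite}

\begin{prop}\label{prop:finite}
Let $u$ be the mean of the variables in $J$. Then $Q_J=K_J\otimes\Q[u]$, where $K_J=\ker(\nabla\colon Q_J\to Q_J)$ is finite-dimensional.
\end{prop}
\begin{proof}
The decomposition is Lemma~\ref{lem:translation}. Let $P$ have two blocks and let $w\in M_J$. The element $\sR_P^fw$ satisfies \eqref{eq:mu} for $v=\Delta_P(w)$, so it lies in $D_J$. Hence $\sR_P^f$ kills $Q_J$.

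At any point of affine space whose coordinates are not all equal, some such $\sR_P$ is nonzero. So $Q_J$ is supported on the line where all the $x_j$ agree. Then $K_J\cong Q_J/uQ_J$ is a finitely generated module supported at the origin, and it is therefore finite-dimensional.
\end{proof}

\subsection{Freeness}\label{subsec:free}

For a partition $P=\{J_1,\dots,J_k\}$, put $Q_P=Q_{J_1}\otimes\dots\otimes Q_{J_k}$, and let $\overline\Delta_P\colon M_J\to Q_P$ be $\Delta_P$ followed by the quotient map.

\begin{lem}\label{lem:triangular}
If $P$ does not refine $P'$, then $\overline\Delta_P\,\mu_{P'}=0$.
\end{lem}
\begin{proof}
Let $P''$ be the coarsest common refinement of $P$ and $P'$, so that $P''\neq P$. Write $\sR=\sR_{P''/P}$. Two elements in the same block of $P$ but in different blocks of $P''$ lie in different blocks of $P'$. So $\sR$ divides $\sR_{P'}$.

Let $v\in M_{P'}$ and $w=\Delta_P\,\mu_{P'}(v)$. Since $\mu_{P'}(v)\in\sR_{P'}^\kappa M_J$, we have $w\in\sR^\kappa M_P$. By transitivity,
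\[
\Delta_{P''/P}(w)=\Delta_{P''/P'}\,\Delta_{P'}\,\mu_{P'}(v)=\sR_{P'}^f\,\Delta_{P''/P'}(v)\in\sR^fM_{P''}.
\]
By the characterization \eqref{eq:mu}, $w$ lies in the image of $\mu_{P''/P}$. This map is a tensor product over the blocks of $P$, and at least one block is properly subdivided. So $w$ maps to zero in $Q_P$.
\end{proof}

Choose graded complements $V_J$ to $D_J$ in $M_J$, compatibly with bijections of $J$. This is possible because the groups $\Aut(J)$ are finite. Put $V_P=V_{J_1}\otimes\dots\otimes V_{J_k}$.

\begin{prop}\label{prop:free}
The map $\sum_P\mu_P\colon\bigoplus_PV_P\to M_J$, where $P$ ranges over the unordered partitions of $J$, is an isomorphism.
\end{prop}
\begin{proof}
Surjectivity follows by induction on $|J|$, using $M_J=V_J\oplus D_J$ and associativity.

Suppose that $\sum_{P'}\mu_{P'}(v_{P'})=0$ with the $v_{P'}$ not all zero. Among the partitions with nonzero terms, choose $P$ with the fewest blocks. Then $P$ refines none of the others. Applying $\overline\Delta_P$ and Lemma~\ref{lem:triangular} gives $\sR_P^f\,\overline v_P=0$, where $\overline v_P$ is the image of $v_P$ in $Q_P$. By Lemma~\ref{lem:translation}, $\overline v_P=0$. Since $V_P\to Q_P$ is an isomorphism, $v_P=0$, which is a contradiction.
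\end{proof}

\subsection{Proofs of Theorem~\ref{thm:main} and Corollary~\ref{cor:integrality}}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The hypothesis is that $f\ge2\kappa$. Choose one set $J(n)$ of each type $n$, and shift gradings as in Proposition~\ref{prop:algebra}. Then $\cH_f$ is the direct sum of the coinvariants of $\Aut J(n)$ on $M_{J(n)}$. The product $*$ is compatible with bijections, so it descends to $\cH_f$. Proposition~\ref{prop:algebra} gives property 1.

Let $V_n$ be the coinvariants of $V_{J(n)}$. Proposition~\ref{prop:free} remains true with the iterated product $*$ in place of $\mu_P$, since the two differ by signs on homogeneous tensors. Now take coinvariants. An orbit of partitions is determined by the multiset of the types of its blocks. Its stabilizer is generated by the automorphisms of the blocks and the permutations of blocks of equal type, and the latter act with Koszul signs by supercommutativity. So multiplication gives an isomorphism $\Sym(\bigoplus_{n\neq0}V_n)\to\cH_f$.

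The element $u$ and the operator $\nabla$ commute with $\Aut J(n)$. By Proposition~\ref{prop:finite}, we therefore have $V_n\cong\cB_n\otimes\Q[u]$, where $\cB_n$ is the space of coinvariants of $K_{J(n)}$ with its shifted gradings. This space is finite-dimensional, which proves properties 2 and 3.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:integrality}]
If every $\omega_{ij}$ equals $-f$ with $f\ge2\kappa$, take graded dimensions in Theorem~\ref{thm:main}, counting odd classes with a minus sign. This gives the product formula and the stated coefficients of $\Omega_n$.

For other matrices, we use a theorem of Kontsevich--Soibelman \cite[section 6.1, Theorem 9]{KS}, in which our $q$ is their $q^{1/2}$. Call a series in $\Z((q))[[z_1,\dots,z_k]]$ \emph{admissible} if it has the form $\Exp\big(\sum_{\gamma\ne0}g_\gamma z^\gamma/(1-q^2)\big)$ with all $g_\gamma\in\Z[q^{\pm1}]$. The theorem states that, for any symmetric integer matrix $(\eta_{ij})$, multiplying the coefficient of each $z^\gamma$ by $(-q)^{\sum\eta_{ij}\gamma_i\gamma_j}$ preserves admissibility.

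Apply it to the series just treated, with $\eta_{ij}=\omega_{ij}+f$. We regard $\alpha$ and $t$ as two further variables whose rows and columns in $\eta$ are zero. It follows that the coefficient of each $\alpha^it^k$ in $\Omega_n$ is a Laurent polynomial in $q$. Only finitely many of these coefficients are nonzero, because $\Omega_n$ is obtained by a finite computation from finitely many of the series $P_{n'}$, each of which is a polynomial in $\alpha$ and $t$.
\end{proof}

\begin{thebibliography}{KRSS19}

\bibitem[DM20]{DM} B.~Davison and S.~Meinhardt. Cohomological Donaldson--Thomas theory of a quiver with potential, and quantum enveloping algebras. \emph{Invent. Math.} 221 (2020).

\bibitem[DoM21]{DMo} V.~Dotsenko and S.~Mozgovoy. DT invariants from vertex algebras. arXiv:2108.10338.

\bibitem[Efi12]{Efi} A.~I. Efimov. Cohomological Hall algebra of a symmetric quiver. \emph{Compos. Math.} 148 (2012).

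\bibitem[GKM98]{GKM} M.~Goresky, R.~Kottwitz, and R.~MacPherson. Equivariant cohomology, Koszul duality, and the localization theorem. \emph{Invent. Math.} 131 (1998).

\bibitem[GKS16]{GKS} S.~Garoufalidis, P.~Kucharski, and P.~Su\l kowski. Knots, BPS states, and algebraic curves. \emph{Comm. Math. Phys.} 346 (2016).

\bibitem[GSV05]{GSV} S.~Gukov, A.~Schwarz, and C.~Vafa. Khovanov--Rozansky homology and topological strings. \emph{Lett. Math. Phys.} 74 (2005).

\bibitem[Hig26]{Hig} J.~A. Higgins. A geometric approach to the links-quivers correspondence II: rational links. arXiv:2603.01312.

\bibitem[HRW21]{HRW} M.~Hogancamp, D.~E.~V. Rose, and P.~Wedrich. A skein relation for singular Soergel bimodules. arXiv:2107.08117.

\bibitem[KN17]{KN} M.~Kameyama and S.~Nawata. Refined large $N$ duality for knots. arXiv:1703.05408.

\bibitem[KRSS19]{KRSS} P.~Kucharski, M.~Reineke, M.~Sto\v si\'c, and P.~Su\l kowski. Knots-quivers correspondence. \emph{Adv. Theor. Math. Phys.} 23 (2019).

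\bibitem[KS11]{KS} M.~Kontsevich and Y.~Soibelman. Cohomological Hall algebra, exponential Hodge structures and motivic Donaldson--Thomas invariants. \emph{Commun. Number Theory Phys.} 5 (2011).

\bibitem[LMV00]{LMV} J.~M.~F. Labastida, M.~Mari\~no, and C.~Vafa. Knots, links and branes at large $N$. \emph{J. High Energy Phys.} 11 (2000).

\bibitem[LP10]{LP} K.~Liu and P.~Peng. Proof of the Labastida--Mari\~no--Ooguri--Vafa conjecture. \emph{J. Differential Geom.} 85 (2010).

\bibitem[MSV11]{MSV} M.~Mackaay, M.~Sto\v si\'c, and P.~Vaz. The 1,2-coloured HOMFLY-PT link homology. \emph{Trans. Amer. Math. Soc.} 363 (2011).

\bibitem[Oko15]{Oko} A.~Okounkov. Lectures on K-theoretic computations in enumerative geometry. arXiv:1512.07363.

\bibitem[OV00]{OV} H.~Ooguri and C.~Vafa. Knot invariants and topological strings. \emph{Nuclear Phys. B} 577 (2000).

\bibitem[RW16]{RW} D.~E.~V. Rose and P.~Wedrich. Deformations of colored $\mathfrak{sl}_N$ link homologies via foams. \emph{Geom. Topol.} 20 (2016).

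\bibitem[SW21]{SW} M.~Sto\v si\'c and P.~Wedrich. Rational links and DT invariants of quivers. \emph{Int. Math. Res. Not.} (2021).

\bibitem[Wan25]{Wang} J.~Wang. The minimal Rickard complexes of braids on two strands. arXiv:2510.13764.

\bibitem[Wan26]{WangLoop} J.~Wang. Link homology and loop homology. arXiv:2604.25174.

\bibitem[Wed19]{Wed} P.~Wedrich. Exponential growth of colored HOMFLY-PT homology. \emph{Adv. Math.} 353 (2019).

\bibitem[WW17]{WW} B.~Webster and G.~Williamson. A geometric construction of colored HOMFLYPT homology. \emph{Geom. Topol.} 21 (2017).

\bibitem[Xu26]{Xu} Y.~Xu. Colored HOMFLY homology for positive two-strand torus knots. arXiv:2611.35424.

\end{thebibliography}

\end{document}
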